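\documentclass[12pt,headings=small]{scrartcl}
\usepackage[a4paper,left=2.7cm,right=2.7cm]{geometry}
\setkomafont{sectioning}{\rmfamily\bfseries}
\usepackage{times,amsmath,amssymb,amsthm,booktabs}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gl}{\mathrm{Gl}}
\newcommand{\Sl}{\mathrm{Sl}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
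\DeclareMathOperator{\ind}{ind}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{\begin{large}Poles of spinor $L$-functions of $\GSp(6)$\\
and Tate classes on Siegel sixfolds\end{large}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
For cuspidal representations of $\PGSp(6)$ over $\Q$ that belong to the discrete series of Hodge type $(3,3)$ at infinity, we show that a pole of the spinor $L$-function at $s=1$ gives a Hilbert modular threefold with non-zero cohomology class. This proves the Tate conjecture over $\Q$ for those parts of the middle cohomology of Siegel sixfolds whose standard Galois representation is irreducible, and it confirms a prediction of Gross and Savin.\footnote{2020 \textit{Mathematics Subject Classification.} Primary 11G18; Secondary 11F46, 11F70, 14C25, 22E46.}
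\end{abstract}

\section{Introduction}

Fix a cuspidal automorphic representation $\Pi$ of $\PGSp(2n)$ over $\Q$. Poles of its spinor $L$-function should be explained by periods, and for cohomological $\Pi$ the Tate conjecture asks for algebraic cycles on the Siegel modular variety.

In genus two the relevant subgroups are
$H=\{h\in\Gl(2,K)\mid \det h\in\Q^\times\}$ for quadratic algebras $K$.
Piatetski-Shapiro \cite{PS83,PS97} related poles to $H$-periods, and Weissauer \cite{We} proved the Tate conjecture for Siegel threefolds.
R\"osner and Weissauer \cite{RW} established the local counterpart for non-cuspidal representations with anisotropic Bessel models: exceptional poles correspond exactly to $H$-functionals. Their proof consists of a test vector theorem and a classification of these functionals.

We solve the global problem in genus three. Here the subgroups are
\[
 H_E=\{h\in\Gl(2,E)\mid\det h\in\Q^\times\}/\Q^\times\ \subseteq\ G=\PGSp(6)
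\]
for \'etale cubic algebras $E$. For totally real $E$ they define Hilbert modular threefolds in the Siegel sixfold. These have codimension three, so the Lefschetz theorem on $(1,1)$-classes is no longer available.
Gross and Savin \cite{GrS} predicted that, for a lift $\Pi$ from $G_2$, the class of such a threefold splits off a line from the rank eight motive of $\Pi$.
Poles at $s=1$ were related to lifts from $G_2$ by Ginzburg and Jiang \cite{GJ} for generic $\Pi$ and by Gan and Savin \cite{GaS} in general, compare Chenevier and Gan \cite{CG}.
The closest earlier result on the cycles is due to Cauchi, Lemma and Rodrigues Jacinto \cite{CLR}. For $E=\Q\times K$ they express the cycle class through a residue of the zeta integral of Pollack and Shah \cite{PoS}. This yields the prediction if $\Pi$ has a certain Fourier coefficient attached to $K$ and if an archimedean integral does not vanish.

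Theorem~\ref{thm:cycles} needs neither hypothesis. If $\Pi_\infty$ is a discrete series of Hodge type $(3,3)$ and $L(s,\Pi,\spin)$ has a pole at $s=1$, then the cycle of some totally real $E$ pairs non-trivially with $\Pi$. Weight and level are arbitrary. For tempered $\Pi$ this holds for infinitely many cubic fields $E$, and the converse is true as well (corollary~\ref{cor:equivalence}).
If the seven-dimensional Galois representation of $\Pi$ is irreducible, the threefolds span all Galois invariant classes attached to $\Pi$, see theorem~\ref{thm:Tate}.

The known results on $G_2$ lead quickly to a non-zero period over some $H_E$. It remains to see that $E$ is totally real and that the period does not vanish on the particular vectors which define cohomology classes. As in \cite{RW}, this is a question about $H$-functionals and their test vectors, now at the real place and for a subgroup that is not spherical. Theorem~\ref{thm:real} answers it, and table~\ref{tab:real} displays the result. The proof uses the theta correspondence with $\mathrm{O}(2,6)$, which turns $\Pi_\infty$ into a holomorphic discrete series. The table resembles the results of Wallach \cite{Wa} on Fourier coefficients of quaternionic representations, which we do not use.

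\begin{table}
\begin{center}
\caption{$H$-functionals on the discrete series $\pi_\lambda$ of Hodge type $(3,3)$.\label{tab:real}}
\begin{small}
\begin{tabular}{llll}
\toprule
$H$ & Condition & Dimension & Test vectors\\
\midrule
$\Sl(2,\R)^3$ & $\lambda_1=\lambda_2+\lambda_3$ & $\leq\lambda_2-\lambda_3+1$ & the cohomological vectors\\
$\Sl(2,\R)^3$ & $\lambda_1\neq\lambda_2+\lambda_3$ & $0$ & ---\\
$\Sl(2,\R)\times\Sl(2,\C)$ & & $0$ & ---\\
\bottomrule
\end{tabular}
\end{small}
\end{center}
\end{table}

\section{Preliminaries}

Let $W=\Q^6$ carry a symplectic form, let $G=\PGSp(W)$, and let $J$ be the Jordan algebra of self-adjoint endomorphisms of $W$. The characteristic polynomial of $a\in J$ is the square of a monic cubic polynomial $f_a$, and $f_a(a)=0$. For an \'etale cubic algebra $E$, an isometry from $(E^2,\mathrm{tr}_{E/\Q}\circ\det)$ to $W$ embeds the algebraic group $H_E$ in $G$.

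\begin{lem}\label{lem:orbit}
For a monic separable cubic $f$, the elements $a\in J$ with $f_a=f$ form a single $G(\Q)$-orbit. The stabilizer is $H_E$ with $E=\Q[x]/(f)$.
\end{lem}
\begin{proof}
Such an $a$ makes $W$ a free $E$-module of rank two. The symplectic form is the trace of a unique $E$-bilinear symplectic form, and this has a symplectic basis. An $E$-linear map multiplies the latter form by its determinant.
\end{proof}

Automorphic forms are smooth and need not be finite under a maximal compact subgroup. The \emph{period} of a cusp form $\varphi$ on $G$ is the absolutely convergent integral
\[
 P_E(\varphi)=\int_{H_E(\Q)\backslash H_E(\A)}\varphi(h)\,dh\ .
\]
An irreducible cuspidal $\Pi=\Pi_\infty\otimes\Pi_f$ has Satake parameters $c_p\in\mathrm{Spin}(7,\C)$ outside a finite set of primes. By $L(s,\Pi,\spin)$ we mean the partial Euler product $\prod_p\det(1-\spin(c_p)p^{-s})^{-1}$, which is meromorphic by a theorem of Langlands. The stabilizer of a non-isotropic spinor is $G_2(\C)$. A semisimple element is conjugate into $G_2(\C)$ if and only if it has the eigenvalue one in the spin representation, and on $G_2(\C)$ we have $\spin=1\oplus\std$.

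\subsection{Discrete series and cohomology}

Fix the maximal compact subgroup $K=\mathrm{U}(3)$ of $\Sp(6,\R)$ with diagonal torus $T$ and standard weights $\epsilon_1,\epsilon_2,\epsilon_3$. All Lie algebras are complexified. We have $W_\C=W^+\oplus W^-$, where $W^+$ is the standard representation of $K$ with basis $e_i$ and $W^-$ has the dual basis $e_i^*$. The non-compact part of $\fg$ is $\fp=\Sym^2W^+\oplus\Sym^2W^-$. Order the roots by $\epsilon_1>-\epsilon_3>-\epsilon_2>0$. The positive non-compact roots are
\begin{equation}\label{eq:roots}
 2\epsilon_1,\quad\epsilon_1+\epsilon_2,\quad\epsilon_1+\epsilon_3,\qquad
 -2\epsilon_2,\quad-\epsilon_2-\epsilon_3,\quad-2\epsilon_3\ .
\end{equation}
Their root spaces span a subspace $\fu\subseteq\fp$. Let $e_\fu$ generate $\Lambda^6\fu$.

For integers $\lambda_1\geq\lambda_2\geq\lambda_3\geq0$ with even sum, let $V=V_\lambda$ be the corresponding irreducible algebraic representation of $G$. It is self-dual. We realize $V_\C$ in a tensor power of $W_\C$, with highest weight vector
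\[
 v_\lambda=e_1^{\otimes(\lambda_1-\lambda_2)}\otimes(e_1\wedge e_3^*)^{\otimes(\lambda_2-\lambda_3)}
 \otimes(e_1\wedge e_3^*\wedge e_2^*)^{\otimes\lambda_3}\ .
\]
Hermitian products on tensor spaces are induced from the one for which the $e_i,e_i^*$ are orthonormal.

Let $\pi_\lambda$ be the $(\fg,K)$-module of the discrete series of $\Sp(6,\R)$ with Harish-Chandra parameter $(\lambda_1+3,-\lambda_3-1,-\lambda_2-2)$. We need the following facts \cite{VZ}. The lowest $K$-type $F_\mu$ has multiplicity one and highest weight
\[
 \mu=(\lambda_1+4,\,-\lambda_3-2,\,-\lambda_2-2)\ .
\]
The highest weight of every $K$-type is $\mu$ plus a sum of roots from \eqref{eq:roots}. The space $H^6(\fg,K;\pi_\lambda\otimes V_\C)=\Hom_K(\Lambda^6\fp\otimes V_\C,\pi_\lambda)$ is one-dimensional. It is therefore spanned by the orthogonal projection
\[
 c:\Lambda^6\fp\otimes V_\C\longrightarrow F_\mu
\]
onto the $K$-module generated by $e_\fu\otimes v_\lambda$. The discrete series of $G(\R)$ whose restriction to $\Sp(6,\R)$ is $\pi_\lambda\oplus\pi_\lambda^\vee$ is said to have \emph{weight $\lambda$ and Hodge type $(3,3)$}. Among the four discrete series of $G(\R)$ with the infinitesimal character of $V$, only this one has cohomology in bidegree $(3,3)$.

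Two subgroups $H\subseteq\Sp(6,\R)$ will occur. The first is $\Sl(2,\R)^3$, which preserves the planes $\C e_i\oplus\C e_i^*$ and has maximal compact subgroup $T$. The second is $\Sl(2,\R)\times\Sl(2,\C)\subseteq\Sp(2,\R)\times\Sp(4,\R)$ with maximal compact subgroup $\mathrm{U}(1)\times\SU(2)$. An \emph{$H$-functional} is a linear form on $\pi_\lambda$ that vanishes on $\fh\pi_\lambda$. For $H=\Sl(2,\R)^3$ let $o$ generate $\Lambda^6(\fh\cap\fp)$. The vectors $c(o\otimes\xi)$ with $\xi\in V_\C^{H}$ are the \emph{cohomological vectors}.

\subsection{Hilbert modular threefolds}

For a neat open compact subgroup $U\subseteq G(\A_f)$ let $X$ be the Shimura variety of $G$ of level $U$, a smooth sixfold over $\Q$. Let $E$ be totally real and $g\in G(\A_f)$. The Shimura variety of $H_E$ of level $H_E(\A_f)\cap gUg^{-1}$ is a threefold, and translation by $g$ gives a finite morphism from it to $X$ over $\Q$. Every $\xi\in V^{H_E}$ is a section of the local system $V$ on this threefold. Its image under the Gysin map is the cycle class
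\[
 z(E,g,\xi)\in H^6(X,V)(3)\ ,
\]
see \cite{CLR}. For $\lambda=0$ and $\xi=1$ this is the class of the threefold. In general it comes from an algebraic cycle on a Kuga--Sato variety, because the tensor invariants of $\Sl(2)^3$ are generated by three alternating forms, which correspond to divisors. In $\ell$-adic cohomology $z(E,g,\xi)$ is Galois invariant. For fixed $E$ the span of these classes is stable under Hecke operators.

Let $\Pi$ be cuspidal with $\Pi_\infty$ of weight $\lambda$ and Hodge type $(3,3)$. For $v_f\in\Pi_f^U$ the cocycle $c\otimes v_f$ is a rapidly decreasing closed form, and so defines a class $\alpha(v_f)\in H^6_c(X,V_\C)$ \cite{Bo}. Choose the base point of the symmetric space on the subdomain of $H_E$, so that $\Sl(2,E\otimes\R)$ is the above group $\Sl(2,\R)^3$. Integration over the threefold gives
\begin{equation}\label{eq:pairing}
 \langle z(E,g,\xi),\alpha(v_f)\rangle=C\cdot P_E\bigl(c(o\otimes\xi)\otimes gv_f\bigr)
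\end{equation}
with a constant $C\neq0$ that depends on the measures and the level.

\subsection{The exceptional theta correspondence}

For an octonion algebra $\mathbb{O}$ over $\Q$ there is a dual pair $\Aut(\mathbb{O})\times G$ in an adjoint group of type $E_7$. Let $\Omega$ be the automorphic minimal representation of that group. The theta lift of $\Pi$ is spanned by the functions
\[
 \theta(\varphi)(g')=\int_{G(\Q)\backslash G(\A)}\theta(gg')\,\overline{\varphi(g)}\,dg\ ,\qquad\theta\in\Omega,\ \varphi\in\Pi\ .
\]
We write $G_2$ for the split form of $\Aut(\mathbb{O})$. Let $N$ be the unipotent radical of its Heisenberg parabolic and $Z$ the center of $N$. Over $\Q$ and over $\Q_p$, characters of $N$ correspond to binary cubic forms. The orbits of non-degenerate forms under the Levi subgroup correspond to \'etale cubic algebras, and each orbit contains a monic form \cite{GGS}. In split $E_7$ there is a Heisenberg group $\mathcal{N}\supseteq N$ with the same center, normalized by $G$. Its characters are indexed by $\Q\oplus J\oplus J\oplus\Q$. Let $\mathcal{C}$ be the cone of elements of rank one in this space. We use the following results.

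\begin{enumerate}
\item[(T1)] If $L(s,\Pi,\spin)$ has a pole at $s=1$, then for some $\mathbb{O}$ the theta lift of $\Pi$ is non-zero and cuspidal. It contains an irreducible $\sigma$ whose Satake parameter is conjugate to $c_p$ for almost all $p$. If $\Pi$ is tempered and almost all $c_p$ are conjugate into $G_2(\C)$, then there is a pole at $s=1$. See \cite[thm.~1.1, thm.~10.1 and its proof]{GaS}.
\item[(T2)] If $\mathbb{O}$ is not split, then $\Aut(\mathbb{O})(\R)$ is compact and the restriction of $\Omega_\infty$ to $\Sp(6,\R)$ is a direct sum of holomorphic and antiholomorphic discrete series \cite{GrS}.
\item[(T3)] Let $\mathbb{O}$ be split and $p$ odd. For $x\neq0$ the $(\mathcal{N},x)$-coinvariants of $\Omega_p$ vanish unless $x\in\mathcal{C}$. In that case they form a line, on which the stabilizer of $x$ in $G(\Q_p)$ acts trivially. The elements of $\mathcal{C}$ whose restriction to $N$ is a monic form $f$ correspond $G$-equivariantly to the $a\in J$ with $f_a=f$. See \cite[\S\S6--7]{MS} and \cite{GrS}.
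\item[(T4)] Every cuspidal representation of $G_2$ has a non-zero Fourier coefficient for some non-degenerate character of $N$ \cite[thm.~3.1]{Gan}.
\end{enumerate}

\section{Poles give rise to algebraic cycles}

The first lemma is the unfolding argument of Gross and Savin \cite{GrS}, carried out for the split groups.

\begin{lem}\label{lem:unfold}
If the theta lift of $\Pi$ to $G_2$ has a non-zero Fourier coefficient for a character attached to the \'etale cubic algebra $E$, then $P_E$ is non-zero on $\Pi$.
\end{lem}
\begin{proof}
We may assume that the character $\chi$ is given by a monic form. Write $\theta_x$ for the Fourier coefficients of $\theta\in\Omega$ along $\mathcal{N}$. By (T3) and lemma~\ref{lem:orbit}, the $(N,\chi)$-coefficient of $\theta$ is
\[
 y\longmapsto\sum_{\gamma\in H_E(\Q)\backslash G(\Q)}\theta_x(\gamma y)
\]
for one element $x\in\mathcal{C}$ with stabilizer $H_E$. The functional $\theta\mapsto\theta_x(1)$ is invariant under $H_E(\Q)$, and by (T3) under $H_E(\Q_p)$ for all odd $p$. By weak approximation it is invariant under $H_E(\A)$. The $(N,\chi)$-coefficient of $\theta(\varphi)$ at $g'$ is therefore
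\[
 \int_{H_E(\A)\backslash G(\A)}\theta_x(gg')\,\overline{P_E(\Pi(g)\varphi)}\,dg\ .
\]
The unfolding is justified because $\sum_x|\theta_x|$ has moderate growth and $\varphi$ decreases rapidly.
\end{proof}

The next lemma controls $E$ at finitely many primes. It refines the observation in \cite{GGS} that an automorphic form on $G_2$ is determined by its constant term along $Z$. For a finite set $S$ of primes put $\Q_S=\prod_{p\in S}\Q_p$.

\begin{lem}\label{lem:local-global}
Let $\sigma=\sigma_S\otimes\sigma^S$ be an irreducible cuspidal representation of $G_2$. Let $\chi_S$ be a character of $N(\Q_S)$ attached to \'etale cubic algebras $E_p$, $p\in S$, and suppose that the $(N,\chi_S)$-coinvariants of $\sigma_S$ are non-zero. Then $\sigma$ has a non-zero Fourier coefficient attached to some $E$ with $E\otimes\Q_p\cong E_p$ for all $p\in S$.
\end{lem}
\begin{proof}
Let $\alpha$ and $\beta$ be the short and the long simple root. Then $Z$ is the root group of $3\alpha+2\beta$. Let $A\subseteq N$ be the product of $Z$ and the root group of $3\alpha+\beta$. The subgroup $\Sl(2)$ attached to $\beta$ acts on $A$ by the standard representation. Monic forms restrict to a fixed non-trivial character $\psi$ of $A(\Q)\backslash A(\A)$, whose stabilizer $U'$ in $\Sl(2)$ is isomorphic to $\GG_a$.

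Each $v'\in\sigma^S$ defines a functional on the coinvariants $(\sigma_S)_{A,\psi}$ by
\[
 v\longmapsto\int_{A(\Q)\backslash A(\A)}(v\otimes v')(a)\,\psi(a)^{-1}\,da\ .
\]
We claim that the common kernel $B$ of these functionals is zero. It is stable under $U'(\Q)$, hence under $U'(\Q_S)$ by density. Regard $\sigma_S$ as the space of compactly supported sections of a sheaf on the dual group of $A(\Q_S)$, as in \cite[\S5]{BZ}. The orbit of $\psi$ under $\Sl(2,\Q_S)$ is open. Therefore $\sigma_S$ contains the compactly induced representation
\[
 \ind_{U'A(\Q_S)}^{\Sl(2)A(\Q_S)}(B)\ .
\]
Let $v$ lie in this subspace. The constant term of $v\otimes v'$ along $A$ vanishes at the identity, since the trivial character is outside the open orbit. The other Fourier coefficients along $A$ vanish there as well, since $\Sl(2,\Q)$ permutes the non-trivial rational characters transitively. Thus $(v\otimes v')(1)=0$ for all $v'$. Each form $v\otimes v'$ then vanishes on the dense subset $G_2(\Q)G_2(\A^S)$ of $G_2(\A)$. This gives $v=0$ and proves the claim.

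We may assume that $\chi_S$ is monic. Its orbit $O$ under the Levi subgroup is open in the dual group of $(N/Z)(\Q_S)$. Regard $(\sigma_S)_Z$ as the space of sections of a sheaf on this dual group. Choose $v\in\sigma_S$ whose section is supported in $O$ and is non-zero at $\chi_S$. The image of $v$ in $(\sigma_S)_{A,\psi}$ is then non-zero. By the claim, some $v\otimes v'$ has a non-zero $(A,\psi)$-coefficient at the identity. This is the sum of the $(N,\chi)$-coefficients over the rational characters $\chi$ that extend $\psi$. One summand is non-zero, and by the choice of $v$ its character lies in $O$.
\end{proof}

\begin{prop}\label{prop:period}
Let $\Pi$ be an irreducible cuspidal representation of $G(\A)$ with $\Pi_\infty$ of Hodge type $(3,3)$, such that $L(s,\Pi,\spin)$ has a pole at $s=1$. Then $P_E$ is non-zero on $\Pi$ for some \'etale cubic algebra $E$. If $\Pi$ is tempered, one can prescribe $E\otimes\Q_p$ for any finite set of sufficiently large primes $p$.
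\end{prop}
\begin{proof}
Take $\mathbb{O}$ and $\sigma$ from (T1). Since $\pi_\lambda$ is neither holomorphic nor antiholomorphic, $\mathbb{O}$ is split by (T2). The first assertion follows from (T4) and lemma~\ref{lem:unfold}.

Let $\Pi$ be tempered. For large $p$ the representation $\sigma_p$ is a constituent of a unitary unramified principal series of $G_2(\Q_p)$, and such principal series are irreducible \cite{Ke}. Write $\sigma_p$ as an induced representation from the parabolic opposite to the Heisenberg parabolic. The functions supported on the open cell show that $\sigma_p$ contains $C_c^\infty(N(\Q_p))$ as an $N(\Q_p)$-module. By exactness, its coinvariants are non-zero for every character of $N(\Q_p)$. Now apply lemmas~\ref{lem:local-global} and~\ref{lem:unfold}.
\end{proof}

\begin{thm}\label{thm:cycles}
Fix an irreducible cuspidal representation $\Pi$ of $G(\A)$ with $\Pi_\infty$ of weight $\lambda$ and Hodge type $(3,3)$. Suppose that $L(s,\Pi,\spin)$ has a pole at $s=1$. Then $\lambda_1=\lambda_2+\lambda_3$, and there is a totally real \'etale cubic algebra $E$ with the following property. For every neat level $U$ and every non-zero $v_f\in\Pi_f^U$ there are $g\in G(\A_f)$ and $\xi\in V^{H_E}$ with
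\[
 \langle z(E,g,\xi),\alpha(v_f)\rangle\neq0\ .
\]
If $\Pi$ is tempered, infinitely many totally real cubic fields $E$ have this property.
\end{thm}
\begin{proof}
Take any $E$ for which $P_E$ is non-zero on $\Pi$; one exists by proposition~\ref{prop:period}. After conjugation in $G(\R)$, the group $H=\Sl(2,E\otimes\R)$ is one of the two groups in table~\ref{tab:real}. An element of $H_E(\R)$ with negative similitude factor exchanges the two summands of $\Pi_\infty$ under $\Sp(6,\R)$, so $P_E$ is non-zero on both. The $K$-finite vectors are dense, and the translates of $v_f$ span $\Pi_f$. Hence for some $g$ the $H$-functional
\[
 l:\pi_\lambda\to\C\ ,\qquad v\mapsto P_E(v\otimes gv_f)
\]
is non-zero. By theorem~\ref{thm:real} below, $E$ is totally real, $\lambda_1=\lambda_2+\lambda_3$, and $l(c(o\otimes\xi))\neq0$ for some $\xi\in V^H_\C$. Since $V^H_\C=V^{H_E}\otimes\C$, we may take $\xi$ rational. Equation~\eqref{eq:pairing} gives the assertion.

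For tempered $\Pi$ we may prescribe that $E\otimes\Q_p$ is a field at one large prime. Varying the condition at further primes gives infinitely many $E$.
\end{proof}

\section{$H$-functionals at the real place}

Let $\fg'=\mathfrak{k}'\oplus\fq^+\oplus\fq^-$ be the Lie algebra of $\mathrm{O}(2,6)$ and put $K'=\SO(2)\times\SO(6)$. We write $K'$-types as $(k;\nu_1,\nu_2,\nu_3)$ and call $k$ the \emph{energy}. The abelian subalgebras $\fq^\pm$ have energy $\pm1$ and bases $Y^\pm_1,\dots,Y^\pm_6$. A dot denotes the standard bilinear form in six variables.

The Fock model of the Weil representation of $\Sp(2n,\R)\times\mathrm{O}(2,6)$ is the polynomial ring
\[
 \FF_n=\C[z_i^+,z_i^-,w_{ia}\mid 1\leq i\leq n,\ 1\leq a\leq6]\ ,\qquad \FF_{m+n}=\FF_m\otimes\FF_n\ ,
\]
see \cite{Ho} and \cite[\S7]{KM}. The group $\mathrm{U}(n)$ acts on $z^+$ and $z^-$ by the standard representation and on each $(w_{ia})_i$ by its dual, and the resulting action on $\FF_n$ is twisted by $\det^{-2}$. The variables $z_i^\pm$ have energy $\pm1$, and $\SO(6)$ acts on the vectors $w_i=(w_{ia})_a$. With $*$ standing for non-zero constants, the two halves of the non-compact part of $\mathfrak{sp}(2n)$ act by
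\begin{equation}\label{eq:sp}
 z_i^+z_j^-+z_j^+z_i^-+*\,\partial_{w_i}\!\cdot\partial_{w_j}\ ,\qquad
 w_i\cdot w_j+*\,(\partial_{z_i^+}\partial_{z_j^-}+\partial_{z_j^+}\partial_{z_i^-})\ ,
\end{equation}
and $\fq^\pm$ acts by
\begin{equation}\label{eq:so}
 Y_a^\pm=\sum_i\bigl(z_i^\pm w_{ia}+*\,\partial_{z_i^\mp}\partial_{w_{ia}}\bigr)\ .
\end{equation}

The theta lift of $\pi_\lambda$ to $\mathrm{O}(2,6)$ is a discrete series with Harish-Chandra parameter $(\lambda_1+3;\lambda_2+2,\lambda_3+1,0)$, see Li \cite{Li} and Paul \cite{Pa}. The first entry is the largest, so its restriction to the identity component contains a holomorphic discrete series $\tau$. We obtain an equivariant surjection
\begin{equation}\label{eq:theta}
 \FF_3\twoheadrightarrow\pi_\lambda\otimes\tau\ ,\qquad
 \tau\cong\C[Y^+]\otimes\tau_0\ ,\qquad\tau_0=(\lambda_1+6;\lambda_2,\lambda_3,0)\ .
\end{equation}
In particular $\tau$ is free over $\C[Y^+]$, and all its $K'$-types satisfy
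\begin{equation}\label{eq:gap}
 k-\nu_1\geq\lambda_1+6-\lambda_2\geq6\ .
\end{equation}

We also need the harmonic polynomials in two vectors $w_1,w_2\in\C^6$. They form a complement to the ideal generated by the $w_i\cdot w_j$. Under $\SO(6)\times\Sl(2)$ they decompose as
\begin{equation}\label{eq:harmonics}
 \bigoplus_{\nu_1\geq\nu_2\geq0}(\nu_1,\nu_2,0)\otimes\Sym^{\nu_1-\nu_2}\C^2\ ,
\end{equation}
where each summand has degree $\nu_1+\nu_2$ \cite{KV}.

\begin{lem}\label{lem:real-plane}
The $(\fg',K')$-module $\FF_1/\mathfrak{sl}(2)\FF_1$ is a direct sum $L^+\oplus L^-$. Here $L^\pm$ is generated over $\C[Y^\pm]$ by the class $m^\pm$ of $(z^\pm)^2$, and $m^\pm$ is annihilated by $\fq^\mp$ and by $Y^\pm\cdot Y^\pm$.
\end{lem}
\begin{proof}
By the first operator in \eqref{eq:sp}, every multiple of $z^+z^-$ is congruent to a polynomial of lower degree. Only monomials of $\mathrm{U}(1)$-weight zero survive in the quotient. It is therefore spanned by the classes of $(z^\pm)^{b+2}h(w)$ with $h$ homogeneous of degree $b\geq0$. These have energy $\pm(b+2)$. Since the energies $0$ and $\pm1$ do not occur, the parts of positive and negative energy are submodules, and $\fq^\mp m^\pm=0$. On polynomials free of $z^\mp$, the operator $Y_a^\pm$ is multiplication by $z^\pm w_a$. So $m^\pm$ generates $L^\pm$. Finally, the second operator in \eqref{eq:sp} sends $(z^\pm)^4$ to $(z^\pm)^4\,w\cdot w$, whose class is $(Y^\pm\cdot Y^\pm)m^\pm$.
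\end{proof}

\begin{lem}\label{lem:complex-plane}
Let $D$ be the module of coinvariants of $\FF_2$ under the Lie algebra of $\Sl(2,\C)\subseteq\Sp(4,\R)$. Every $K'$-type of $D$ satisfies $|k|\leq\nu_1-\nu_2$. Every $K'$-type of $D/\fq^+D$ satisfies $k\leq0$.
\end{lem}
\begin{proof}
Up to isogeny the embedding is $\SO(3,1)\subseteq\SO(3,2)$. The non-compact part of the smaller Lie algebra thus projects isomorphically to each half of the non-compact part of $\mathfrak{sp}(4)$. By \eqref{eq:sp} it contains, for all $i,j$, an operator that is multiplication by $w_i\cdot w_j$ plus terms which do not raise the degree in $w$. By induction on this degree, $D$ is spanned by the polynomials that are harmonic in $w$, hence by the $\SU(2)$-invariant ones among them. An invariant of degree $a$ in $z^+$ and degree $b$ in $z^-$ that belongs to the summand $\nu$ of \eqref{eq:harmonics} requires
\[
 (\Sym^a\C^2\otimes\Sym^b\C^2\otimes\Sym^{\nu_1-\nu_2}\C^2)^{\SU(2)}\neq0\ .
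\]
So its energy $k=a-b$ satisfies $|k|\leq\nu_1-\nu_2$.

The ring of $\SU(2)$-invariants in $\FF_2$ is generated by its quadratic elements. The generators of positive energy are $\sum_iz_i^+w_{ia}$. By \eqref{eq:so}, every invariant of positive energy is congruent modulo $\fq^+\FF_2$ to an invariant of lower degree and the same energy. Induction on the degree proves the second assertion.
\end{proof}

\begin{lem}\label{lem:vanishing}
If $R$ is one of the modules $L^+\otimes L^+$, $L^+\otimes L^-$, $L^-\otimes L^-$ or $D$, then $\Hom_{\fg',K'}(R\otimes L^-,\tau)=0$. Further, $\Hom_{\fg',K'}(D\otimes L^+,\tau)=0$.
\end{lem}
\begin{proof}
Suppose that $\Phi:R\otimes L^-\to\tau$ is non-zero. The subspace $R\otimes m^-$ generates $R\otimes L^-$, so $\Phi_0(r)=\Phi(r\otimes m^-)$ defines a non-zero map $R\to\tau$. It commutes with $\fq^+$ and $\SO(6)$ and lowers the energy by two.

Let $R=L^\pm\otimes L^-$. The operator $Y^+\cdot Y^+$ vanishes on $L^+$, and each $Y_a^+$ is locally nilpotent on $L^-$. So $Y^+\cdot Y^+$ is locally nilpotent on $R$. It is injective on $\tau$, which contradicts $\Phi_0\neq0$.

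In the other two cases choose a $K'$-type $(k;\nu)$ of least energy in the image of $\Phi_0$. Then $(k+2;\nu)$ occurs in $R/\fq^+R$. For $R=D$, lemma~\ref{lem:complex-plane} gives $k\leq-2$. For $R=L^+\otimes L^+$, lemma~\ref{lem:real-plane} shows that $R/\fq^+R$ is a quotient of
\[
 \C[y_1,y_2]/(y_1\cdot y_1,\ y_2\cdot y_2,\ y_1+y_2)\cong\C[y]/(y\cdot y)\ ,
\]
where $y_i$ is the action of $Y^+$ on the $i$-th factor and the generator has energy four. The $K'$-types are $(b+4;b,0,0)$, so $k-\nu_1=2$. Both cases contradict \eqref{eq:gap}.

A non-zero morphism $D\otimes L^+\to\tau$ gives a non-zero invariant linear form on $D\otimes L^+\otimes\tau^\vee$. Since $\fq^-m^+=0$, the subspace $m^+\otimes\tau_0^\vee$ generates $m^+\otimes\tau^\vee$ under $\fq^-$, and hence all of $L^+\otimes\tau^\vee$ under $\fg'$. The linear form is thus non-zero on $D\otimes m^+\otimes\tau_0^\vee$. So $D$ contains the $K'$-type $(\lambda_1+4;\lambda_2,\lambda_3,0)$, which contradicts lemma~\ref{lem:complex-plane}.
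\end{proof}

\begin{prop}\label{prop:lowest}
If $l$ is a non-zero $H$-functional on $\pi_\lambda$, then $H=\Sl(2,\R)^3$ and $\lambda_1=\lambda_2+\lambda_3$, and $l$ is non-zero on the lowest $K$-type $F_\mu$.
\end{prop}
\begin{proof}
Composing \eqref{eq:theta} with $l\otimes\mathrm{id}$ gives a surjection $\Phi:\FF_3/\fh\FF_3\to\tau$. For $H=\Sl(2,\R)\times\Sl(2,\C)$ the source is $(L^+\oplus L^-)\otimes D$, which lemma~\ref{lem:vanishing} excludes. So $H=\Sl(2,\R)^3$ and the source is $(L^+\oplus L^-)^{\otimes3}$. By the same lemma, $\Phi$ vanishes on every summand that has a factor $L^-$. Hence $(L^+)^{\otimes3}$ maps onto $\tau$.

Taking $\fq^+$-coinvariants, we see that $\tau_0$ is a quotient of
\[
 \C[y_1,y_2,y_3]/(y_i\cdot y_i,\ y_1+y_2+y_3)\cong\C[y_1,y_2]/(y_1\cdot y_1,\ y_1\cdot y_2,\ y_2\cdot y_2)\ ,
\]
with the generator in energy six. By \eqref{eq:harmonics} the $K'$-types of this module are $(6+\nu_1+\nu_2;\nu_1,\nu_2,0)$. This shows $\lambda_1=\lambda_2+\lambda_3$.

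Let $\mathcal{P}\subseteq\FF_3$ be the space of polynomials that are homogeneous of degrees $\lambda_1+6$, $0$ and $\lambda_1$ in $z^+$, $z^-$ and $w$. Its image contains the part of $(L^+)^{\otimes3}$ of energy $\lambda_1+6$, so $\Phi$ is non-zero on $\mathcal{P}$. The space $\mathcal{P}$ is stable under $K$. Each of its weights has first entry at most $\lambda_1+4$, and the sum of its entries is zero.

Consider a $K$-type common to $\mathcal{P}$ and $\pi_\lambda$. Its highest weight is $\mu$ plus a sum of roots from \eqref{eq:roots}. The bound on the first entry excludes the first three roots. Since the entries of $\mu$ have sum zero, the last three roots are then excluded too. Thus \eqref{eq:theta} maps $\mathcal{P}$ into $F_\mu\otimes\tau$, and $l$ is non-zero on $F_\mu$.
\end{proof}

\begin{lem}\label{lem:span}
For $\lambda_1=\lambda_2+\lambda_3$ the space $F_\mu^T$ has dimension $\lambda_2-\lambda_3+1$ and consists of the cohomological vectors.
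\end{lem}
\begin{proof}
Put $d=\lambda_2-\lambda_3$. A Gelfand--Tsetlin pattern of weight zero is determined by its middle row $(x,-x)$, where $\mu_2\geq-x\geq\mu_3$. So $\dim F_\mu^T\leq d+1$. Cohomological vectors are $T$-invariant, and it suffices to find $d+1$ independent ones.

The kernel of $c$ is the orthogonal complement of $K(e_\fu\otimes v_\lambda)$. The space of cohomological vectors therefore has the same dimension as the space of real analytic functions
\[
 K\ni k\longmapsto(ke_\fu,o)\,(kv_\lambda,\xi)\ ,\qquad\xi\in V_\C^H\ .
\]
Write $x=ke_1$, $u=ke_3^*$ and $u'=ke_2^*$. Then $k\fu=xW^+\oplus\Sym^2(x^\perp)$, where $x^\perp\subseteq W^-$ is the annihilator of $x$. The orthogonal projection $\fp\to\fh\cap\fp$ takes the diagonal entries of two symmetric matrices. Let $x$ be proportional to $(1,1,1)$. The projection is clearly injective on $xW^+$. It is injective on $\Sym^2(x^\perp)$, because a symmetric $3\times3$ matrix with zero diagonal and zero row sums vanishes. So $(ke_\fu,o)$ is not identically zero. As $K$ is connected, we can drop this factor.

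The Lie algebra $\fh$ is stable under taking adjoints, so $(\,\cdot\,,\xi)$ runs through all $\fh$-invariant linear forms on $V_\C$. Let $\omega_i$ be the $\fh$-invariant alternating form on $W_\C$ with $\omega_i(e_i,e_i^*)=1$ that vanishes on the other two planes. Since $\lambda_1-\lambda_2=\lambda_3$, the tensor $kv_\lambda$ is, up to the order of its factors,
\[
 (x\wedge u)^{\otimes d}\otimes\bigl(x\otimes(x\wedge u\wedge u')\bigr)^{\otimes\lambda_3}\ .
\]
Apply $\omega_1$ to $j$ of the factors $x\wedge u$ and $\omega_2$ to the other $d-j$. To the remaining factors apply the invariant form $v\otimes t\mapsto(\omega_1\wedge\omega_2(v,\cdot))(t)$ on $W_\C\otimes\Lambda^3W_\C$. We obtain the functions
\[
 (x_1u_1)^j\,(x_2u_2)^{d-j}\,\bigl(x_1x_2(u_1u_2'-u_2u_1')\bigr)^{\lambda_3}\ ,\qquad 0\leq j\leq d\ .
\]
The last factor is not identically zero, and the ratio $x_1u_1/x_2u_2$ is not constant on $K$. Hence these $d+1$ functions are linearly independent.
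\end{proof}

\begin{thm}\label{thm:real}
The representation $\pi_\lambda$ has no non-zero $H$-functional unless $H=\Sl(2,\R)^3$ and $\lambda_1=\lambda_2+\lambda_3$. In that case every non-zero $H$-functional is non-zero on a cohomological vector, and the space of $H$-functionals has dimension at most $\lambda_2-\lambda_3+1$.
\end{thm}
\begin{proof}
The first assertion is part of proposition~\ref{prop:lowest}. A non-zero $H$-functional is $T$-invariant and non-zero on $F_\mu$, so it is non-zero on $F_\mu^T$. Now apply lemma~\ref{lem:span}.
\end{proof}

\section{Conclusion}

We apply theorem~\ref{thm:cycles} to \'etale cohomology. Fix an isomorphism $\C\cong\overline{\Q}_\ell$ and put $\HH=H^6(X_{\overline{\Q}},V_{\overline{\Q}_\ell})(3)$. For cuspidal $\Pi$ with $\Pi_f^U\neq0$, let $\HH[\Pi]$ be the direct summand on which the spherical Hecke algebras at almost all primes have the generalized eigenvalues given by the $c_p$. Every $c_p$ is conjugate to its inverse, so $\HH[\Pi]=\HH[\Pi^\vee]$. By the congruence relation of Faltings and Chai \cite[VII.4]{FC}, for almost all $p$ the Frobenius at $p$ is annihilated on $\HH$ by the Hecke polynomial with Satake transform $\det(t-\spin(\cdot))$. Its eigenvalues on $\HH[\Pi]$ are thus eigenvalues of $\spin(c_p)$.

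\medskip
\textbf{Poles, cycles and Galois invariants} occur together for all tempered representations.

\begin{cor}\label{cor:equivalence}
For tempered cuspidal $\Pi$ with $\Pi_f^U\neq0$ and $\Pi_\infty$ of weight $\lambda$ and Hodge type $(3,3)$, the following are equivalent.
\begin{enumerate}
\item $L(s,\Pi,\spin)$ has a pole at $s=1$.
\item Some class $z(E,g,\xi)$, with $E$ a totally real cubic field, has non-zero projection to $\HH[\Pi]$.
\item $\HH[\Pi]$ contains a non-zero class fixed by $\mathrm{Gal}(\overline{\Q}/\Q)$.
\end{enumerate}
\end{cor}
\begin{proof}
The pairing with $\alpha(v_f)$ factors through the projection to $\HH[\Pi]$, so theorem~\ref{thm:cycles} shows that 1 implies 2. Clearly 2 implies 3. If 3 holds, then $\spin(c_p)$ has the eigenvalue one for almost all $p$, and (T1) gives 1.
\end{proof}

\textbf{The Tate conjecture} requires in addition an upper bound for the Galois invariants. For this we use the classifications of Arthur \cite{Ar} and Xu \cite{Xu}, and so inherit their dependence on the twisted weighted fundamental lemma.

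Let $\Pi$ be cuspidal, with $\Pi_\infty$ any of the four discrete series of weight $\lambda$. Put $h_i=\lambda_i+4-i$. There is a semisimple Galois representation $\rho$ with values in $\SO(7,\overline{\Q}_\ell)$ whose Frobenius eigenvalues are those of $\std(c_p)$ for almost all $p$. Its Hodge--Tate weights are $0,\pm h_1,\pm h_2,\pm h_3$. It is the sum of the representations attached in \cite[thm.~2.1.1]{BLGGT} to the constituents of the Arthur parameter, compare \cite[\S2]{KS}.

Suppose that $\rho$ is irreducible. This holds, for instance, if $\Pi$ has a Steinberg component \cite{KS}. The Arthur parameter is then a cuspidal representation of $\Gl(7)$, so $\Pi$ is tempered and its Hecke eigenvalues do not occur in Eisenstein series. By \cite{Fr}, the space $\HH[\Pi]$ is cuspidal. By \cite{Xu}, each finite part that occurs in it is automorphic together with each of the four discrete series, with multiplicity one. Hence
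\begin{equation}\label{eq:decomposition}
 \HH[\Pi]=\bigoplus_{\Pi'_f}(\Pi'_f)^U\otimes M(\Pi')\ ,
\end{equation}
where $\Pi'$ is nearly equivalent to $\Pi$ and each Galois module $M(\Pi')$ has dimension eight. Its Hodge--Tate weights are $\frac12(\pm h_1\pm h_2\pm h_3)$ \cite[VI]{FC}.

\begin{thm}\label{thm:Tate}
Fix a cuspidal $\Pi$ with $\Pi_f^U\neq0$ and $\Pi_\infty$ in the discrete series of weight $\lambda$, and suppose that $\rho$ is irreducible. Then the classes in $\HH[\Pi]$ fixed by $\mathrm{Gal}(\overline{\Q}/\Q)$ are spanned by the projections of the classes $z(E,g,\xi)$ for totally real cubic fields $E$. If $L(s,\Pi,\spin)$ has no pole at $s=1$, this space is zero. Otherwise the pole is simple and $M(\Pi)\cong1\oplus\rho$.
\end{thm}
\begin{proof}
We may replace $\Pi_\infty$ by the discrete series of Hodge type $(3,3)$. If there is no pole, corollary~\ref{cor:equivalence} applies. Assume that there is a pole. By (T1) we have $\spin(c_p)=1\oplus\std(c_p)$ for almost all $p$. The $L$-function is then, up to finitely many factors, the product of $\zeta(s)$ and a cuspidal $L$-function of $\Gl(7)$, so the pole is simple. Theorem~\ref{thm:cycles}, applied to $\Pi$ and $\Pi^\vee$, gives $h_1=h_2+h_3$ and shows that $M=M(\Pi)$ and its dual both contain a non-zero invariant vector. The Hodge--Tate weights of $M$ are $0,0,\pm h_1,\pm h_2,\pm h_3$.

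Let $\Gamma$ be the Zariski closure of the image of the Galois group on $\rho\oplus M^{\mathrm{ss}}$. By the congruence relation and Chebotarev's theorem, for every $\gamma\in\Gamma$ the eigenvalues on $M^{\mathrm{ss}}$ are among the eigenvalues on $1\oplus\rho$. So every weight of $M^{\mathrm{ss}}$ under a maximal torus of $\Gamma$ is a weight of $1\oplus\rho$. The Hodge--Tate cocharacter is conjugate into this torus \cite{Se} and separates the seven weights of $\rho$. It follows that all six non-zero weights of $\rho$ occur in $M^{\mathrm{ss}}$.

The restriction of $\rho$ to the identity component $\Gamma^0$ is irreducible. Otherwise it would be a sum of seven conjugate characters, while exactly one of its weights is zero. The highest weight of $\rho$ is maximal among the weights of $M^{\mathrm{ss}}$, so $M^{\mathrm{ss}}$ contains $\rho$ as a $\Gamma^0$-module. Thus $M^{\mathrm{ss}}\cong1\oplus(\rho\otimes\eta)$ for a character $\eta$ of $\Gamma/\Gamma^0$. The group $\rho(\Gamma^0)$ is simple of type $A_1$, $G_2$ or $B_3$, and hence is its own normalizer in $\SO(7)$. Every component of $\Gamma$ therefore contains some $\gamma$ with $\rho(\gamma)=1$, and the condition on eigenvalues gives $\eta(\gamma)=1$. So $\eta=1$. Since $M$ has both a trivial submodule and a trivial quotient, $M\cong1\oplus\rho$.

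The same holds for every $\Pi'$ in \eqref{eq:decomposition}. The Galois invariants of $\HH[\Pi]$ are thus the sum of the pairwise non-isomorphic irreducible Hecke modules $(\Pi'_f)^U$. The projections of the cycle classes span a Hecke submodule. By theorem~\ref{thm:cycles} it has a non-zero component in every summand, so it is the whole sum.
\end{proof}

\textbf{The motives of Gross and Savin} arise when $\Pi$ has a Steinberg component and is a weak lift from a form of $G_2$. Then $\rho$ is irreducible, and (T1) provides the pole. By theorem~\ref{thm:Tate}, the invariant line of $M(\Pi)$ is spanned by the class of a Hilbert modular threefold, and its complement is the seven-dimensional representation $\rho$. This is the decomposition predicted in \cite{GrS}.

For reducible $\rho$, corollary~\ref{cor:equivalence} still produces an algebraic class, but we have not shown that such classes exhaust the Galois invariants. Classes that become invariant only over a larger number field are not treated here.

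\end{document}
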